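\documentclass{article}
\usepackage{amsfonts,amsmath,latexsym}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\del}{\partial}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}{Definition}

\begin{document}

\title{On Constant Mean Curvature Surfaces Joining Dual Sphere Packings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The nine minimal surfaces of Karcher, Pinkall and Sterling in $S^3$, the Schwarz P surface in $\R^3$, and three minimal surfaces of Polthier in $\Hy^3$ each separate the edges of a regular honeycomb from the edges of its dual. We prove that each lies on a complete real analytic family of embedded constant mean curvature surfaces. The family is parameterized by conformal type, and it runs from the packing of balls about the vertices of the honeycomb to the packing of balls inscribed in its cells. The main tool is the conjugation of Jacobi fields, applied on two Euclidean cousins of the surface, which shows that the family can neither branch nor turn back.
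\end{abstract}

\section{Introduction}

A constant mean curvature (CMC) surface in a space form $M=S^3$, $\R^3$ or $\Hy^3$ is a critical point of area under a volume constraint. If the surface has a compact quotient and the mean curvature $H$ is allowed to vary, one expects such surfaces to come in one-parameter families. The implicit function theorem gives a short arc of a family near a nondegenerate minimal surface, and gluing gives short arcs near packings of spheres. In higher genus it is seldom known what happens in between. In this paper we follow whole families, for surfaces with the symmetry of a regular honeycomb.

The symmetry group $G$ of the regular honeycomb $\{p,q,r\}$ is generated by reflections in the faces of a tetrahedron $T$. We number the mirrors $S_1,\dots,S_4$ so that
$$\angle(S_3,S_1)=\pi/p,\qquad \angle(S_1,S_4)=\pi/q,\qquad \angle(S_4,S_2)=\pi/r,$$
and the other three pairs are orthogonal. We assume that $T$ is compact and $q\geq3$. We leave aside the symbols $\{2,q,2\}$, which belong to Lawson's surfaces \cite{L}. Up to duality there remain thirteen honeycombs:
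$$\begin{array}{ll}
S^3: & \{3,3,3\},\ \{4,3,3\},\ \{3,4,3\},\ \{5,3,3\},\\
 & \{2,3,3\},\ \{2,3,4\},\ \{2,4,3\},\ \{2,3,5\},\ \{2,5,3\};\\
\R^3: & \{4,3,4\};\\
\Hy^3: & \{4,3,5\},\ \{5,3,5\},\ \{3,5,3\}.
\end{array}$$

\begin{defn}
A reflection surface is a $G$-equivariant CMC immersion $f:\Sigma\to M$ whose fundamental domain is a quadrilateral $R$ with consecutive sides $\gamma_1,\dots,\gamma_4$, where $f$ maps $\gamma_j$ into $S_j$ and the inner conormal along $\gamma_j$ is the inner normal of $T$ along $S_j$. Its modulus is the number $\tau$ for which $R$ is conformal to $[0,1]\times[0,\tau]$, with $\gamma_1$ as the bottom side.
\end{defn}

Each of these honeycombs has a minimal reflection surface. In $S^3$ they were found by Karcher, Pinkall and Sterling \cite{KPS}. In the order listed, their genera are $6$, $17$, $73$, $601$, $3$, $5$, $7$, $11$ and $19$. In $\R^3$ it is the Schwarz P surface (see \cite{K}), and in $\Hy^3$ they are due to Polthier \cite{P}. We use only two facts from these constructions. The piece $f(R)$ is embedded in $T$. It is also stable for variations fixing its boundary, because it is conjugate to a least area disc and so has the same Jacobi operator.

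The CMC deformations of these surfaces have mostly been studied by computer. Anderson, Davis, Nitsche and Scriven \cite{ADNS} followed the P surface to the cubic sphere packing. Bobenko, Heller and Schmitt \cite{BHS} computed CMC surfaces in $S^3$ and $\R^3$ based on fundamental quadrilaterals. In $\R^3$ the period problem reduces to spherical trigonometry, and Karcher \cite{K} and Gro\ss e-Brauckmann \cite{G} constructed such surfaces by the conjugate Plateau method. No such reduction is available in $S^3$ or $\Hy^3$. The closest earlier result is that of Heller, Heller and Traizet \cite{HHT}. They confirmed, for large $g$, the experimental finding of \cite{HS} that Lawson's surface $\xi_{g,1}$ lies on a complete family ending at a doubly covered sphere. Among the problems they pose is to do the same for the Karcher--Pinkall--Sterling surfaces. Their proof is a perturbation from $g=\infty$, and these nine surfaces have no such parameter. We solve this problem, together with its Euclidean and hyperbolic versions.

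\begin{thm}\label{main-thm}
Each of the thirteen minimal surfaces above belongs to a real analytic family of reflection surfaces $f_\tau$, $0<\tau<\infty$, with the following properties.
\begin{enumerate}
\item The surface $f_\tau$ is embedded and has modulus $\tau$.
\item Up to reparameterization, every reflection surface sufficiently close to a member of the family is itself a member.
\item As $\tau\to\infty$, the surfaces converge to the spheres centered at the vertices of the honeycomb and passing through the midpoints of the adjacent edges. As $\tau\to0$, they converge to the spheres inscribed in the cells. The convergence is in Hausdorff distance. It is smooth, with one sheet for each sphere, away from the edge midpoints in the first case and the face centers in the second.
\end{enumerate}
\end{thm}

When $p=2$ the honeycomb has two antipodal vertices. The first limit is then a doubly covered great sphere, with necks closing at the vertices of a Platonic solid. In general, let $H_+$ and $H_-$ be the mean curvatures of the spheres in the two limits, with respect to their inner normals.

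\begin{cor}\label{main-cor}
Every $H\in(-H_-,H_+)$ is the mean curvature of an embedded reflection surface. In $\Hy^3$ this interval contains $[-1,1]$.
\end{cor}

Our main tool is the conjugate Jacobi field of Korevaar, Kusner and Ratzkin \cite{KKR}, developed further in \cite{GKKRS}. It turns a Neumann Jacobi field into a Dirichlet one, provided certain heights along the mirror curves vanish. We apply it on a Euclidean cousin of $R$, and allow $H$ to vary. The new point is an identity which expresses the variation of the modulus through the heights and the positions of the four mirror planes of the cousin. If the modulus is stationary and the planes are in general position, then all the heights vanish. General position, in turn, follows from monotonicity of the conformal factor, which persists along the family by the maximum principle.

Section \ref{notation} fixes notation and defines the class of admissible surfaces. The conjugate field is constructed in Section \ref{conj-sec}. In Section \ref{adm-sec} we show that admissible surfaces are embedded, that they form an open and closed set, and that the minimal surfaces are among them. Theorem \ref{main-thm} is proved in Section \ref{proof-sec}, and Section \ref{questions} lists some open questions. An appendix treats the surfaces which have no Euclidean cousin of nonzero mean curvature.

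\section{Notation and conventions}\label{notation}

Let $K_0\in\{1,0,-1\}$ be the curvature of $M$. Let $n_j$ be the inner unit normal of $T$ along $S_j$. Put $z_j=\langle\cdot,n_j\rangle$ in the quadric models of $S^3$ and $\Hy^3$, and let $z_j$ be the signed distance to $S_j$ in $\R^3$. The Hessian of $z_j$ is $-K_0z_j$ times the metric. With $c_m=\cos(\pi/m)$ we have
$$\langle n_1,n_3\rangle=-c_p,\qquad\langle n_1,n_4\rangle=-c_q,\qquad\langle n_2,n_4\rangle=-c_r .$$
Let $V_j$ be the vertex of $T$ opposite $S_j$. Then $V_3$ is a vertex of the honeycomb, $V_1$ is an edge midpoint, $V_4$ is a face center and $V_2$ is a cell center. The edge $E$ of $T$ from $V_3$ to $V_1$ lies in $S_2\cap S_4$.

Indices are taken mod $4$. The corners of $R$ are $P_j=\gamma_j\cap\gamma_{j+1}$. The angle is $\pi/q$ at $P_0$ and $\pi/2$ at the other three. We orient $\gamma_j$ from $P_{j-1}$ to $P_j$, denote arclength derivatives by a prime, and let $\eta$ be the inner conormal. The rotation $J$ takes the unit tangent of $\del R$ to $\eta$. We identify $G$-invariant functions on $\Sigma$ with their restrictions to $R$, which satisfy the Neumann condition.

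Write the shape operator as $H+B$, where $B$ is trace-free with eigenvalues $\pm\kappa$, and set
$$\lambda=H^2+K_0 .$$
The Gauss curvature is $\lambda-\kappa^2$. The Jacobi operator and the index form are
$$\calL=\Delta+2\lambda+2\kappa^2,\qquad I(\varphi)=\int_R|\nabla\varphi|^2-2(\lambda+\kappa^2)\varphi^2 .$$
A normal variation $u$ changes $H$ at the rate $\frac12\calL u$. Let $\calA$ be the area of $R$, let $\ell_j$ be the length of $\gamma_j$, and put $k_j=\int_{\gamma_j}\kappa\,ds$.

\begin{lemma}\label{coords}
Identify $R$ conformally with $[0,1]\times[0,\tau]$, so that $P_0=(0,0)$ and $P_1=(1,0)$, and write the metric as $e^{2\omega}(dx^2+dy^2)$. Then the coordinate lines are curvature lines, and $\kappa=Qe^{-2\omega}$ for a constant $Q>0$.
\end{lemma}

{\bf Proof}: A totally umbilic surface orthogonal to $S_1$, $S_2$ and $S_4$ is a sphere about $V_3$, and this is not orthogonal to $S_3$. So the holomorphic Hopf differential is nonzero. It defines a flat cone metric on $R$. The sides are curvature lines, so they are straight in this metric, and each corner angle is a positive multiple of $\pi/2$. Any zero away from the corners adds an angle excess. By Gauss--Bonnet there are no such zeros and all four angles are $\pi/2$. Hence the flat metric is that of a rectangle. \hfill$\square$
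\vskip .1in

We choose the normal $\nu$ so that the $x$-lines have curvature $H+\kappa$. All statements below have a {\em dual} version, obtained by exchanging $x$ with $y$, the indices $1$ with $4$ and $2$ with $3$, and $p$ with $r$. This reverses $\nu$ and replaces $\tau$ by $1/\tau$.

The Gauss equation reads
\begin{equation}\label{gauss}
\omega_{xx}+\omega_{yy}=Q^2e^{-2\omega}-\lambda e^{2\omega},
\end{equation}
and $\omega$ is even across each side. Differentiating, as in \cite{PS}, we see that $\omega_x$ is a Jacobi field on $R\setminus\{P_0\}$. It vanishes on $\gamma_2\cup\gamma_4$ and is Neumann on $\gamma_1\cup\gamma_3$.

Near $P_0$, the function $\zeta=(x+iy)^{2/q}$ is a smooth conformal coordinate on $\Sigma$. With $\varrho=|x+iy|$ we have $\omega=(2/q-1)\log\varrho+\hat\omega$, where $\hat\omega$ is smooth in $\zeta$. Now $\hat\omega_x=O(\varrho^{2/q-1})$, $\hat\omega_{xx}=O(\varrho^{2/q-2})$, and $\hat\omega_x=0$ on $x=0$. Therefore
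\begin{equation}\label{corner}
-\omega_x=x\varrho^{-2}\left(1-2/q+O(\varrho^{2/q})\right).
\end{equation}
Put $\alpha=\pi/2-\pi/q$ and $m(y)=\int_0^1\omega\,dx$. Integrating (\ref{gauss}) gives
\begin{equation}\label{flux}
\frac{dm}{dy}=-\alpha+\int_{[0,1]\times[0,y]}(\kappa^2-\lambda)\,dA,\qquad \int_R\kappa^2\,dA=\alpha+\lambda\calA .
\end{equation}

The modulus $\tau$ is the least Dirichlet integral among functions equal to $0$ on $\gamma_4$ and $1$ on $\gamma_2$, and the minimizer is $x$. So it depends analytically on the metric. Under a normal variation $u$ it changes at the rate
\begin{equation}\label{tau-dot}
\dot\tau=2\int_Ru\,\langle B\nabla x,\nabla x\rangle\,dA=\frac2Q\int_R\kappa^2u\,dA .
\end{equation}

\begin{defn}
A reflection surface is admissible if the following hold.
\begin{enumerate}
\item[(A1)] $\omega_x\leq0$ and $\omega_y\leq0$ on $R\setminus\{P_0\}$.
\item[(A2)] If $\lambda\geq0$, then $\sqrt\lambda\,\ell_j+k_j<\pi$ for $j=2,3$.
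\item[(A3)] $z_{j-1}'\geq0\geq z_{j+1}'$ along $\gamma_j$, for each $j$.
\end{enumerate}
\end{defn}

\begin{lemma}\label{compare}
Let $v\geq0$ be a Jacobi field on $R\setminus\{P_0\}$, not identically zero, which is Neumann on $\gamma_1\cup\gamma_3$. If $\varphi\in H^1(R)$ vanishes on $\gamma_2\cup\gamma_4$ and $I(\varphi)\leq0$, then $\varphi$ is a constant multiple of $v$.
\end{lemma}

{\bf Proof}: By even reflection and the strong maximum principle, $v>0$ off $\gamma_2\cup\gamma_4$. If $\varphi$ vanishes near these two sides, integration by parts gives $I(\varphi)=\int v^2|\nabla(\varphi/v)|^2$. In general, approximation and Fatou's lemma give $I(\varphi)\geq\int v^2|\nabla(\varphi/v)|^2$. \hfill$\square$

\begin{lemma}\label{max}
Assume (A1). Let $w$ be a smooth Jacobi field on $R$ which is nonnegative on $\gamma_2\cup\gamma_4$, and either nonnegative or Neumann on $\gamma_1\cup\gamma_3$. Then $w\geq0$ on $R$. In particular, a Jacobi field which vanishes on $\del R$ is zero.
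\end{lemma}

{\bf Proof}: The negative part $w_-$ has $I(w_-)=0$, so it is a multiple of $-\omega_x$. This field is unbounded by (\ref{corner}), so $w_-=0$. \hfill$\square$

\section{The conjugate Jacobi field}\label{conj-sec}

In this section $\lambda>0$, and we rescale so that $\lambda=1$. The operators $S^\pm=1\pm B$ satisfy the Euclidean Gauss and Codazzi equations. They therefore define two isometric immersions $F^\pm:R\to\R^3$ of mean curvature $1$, the {\em cousins} of $f$ \cite{L}. Both have Jacobi operator $\calL$.

Let $F$ be either cousin, with normal $N$ and shape operator $S$. Thus
$$dN=-dF\circ S,\qquad\Delta F=2N,\qquad\calL N=0 .$$
Each side is both a geodesic and a curvature line. So $e_j=dF(\eta)$ and $d_j=\langle F,e_j\rangle$ are constant along $\gamma_j$. We say that $F$ is {\em in general position} if the four vectors $(e_j,d_j)\in\R^4$ are linearly independent. This does not depend on the choice of origin.

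\begin{prop}\label{conj}
Let $u$ be $G$-invariant with $\calL u=2h$, where $h$ is a constant. Then there is a map $\epsilon:R\to\R^3$, unique up to a constant, with
\begin{equation}\label{eps}
d\epsilon=(N\,du-u\,dN-h\,dF)\circ J .
\end{equation}
The function $\tilde u=\langle\epsilon,N\rangle$ is a Jacobi field. Along $\gamma_j$ the derivative $\epsilon'$ is parallel to $e_j$. The heights $h_j$, defined by $\epsilon(P_j)-\epsilon(P_{j-1})=h_je_j$, satisfy
\begin{equation}\label{heights}
\sum_jh_je_j=0,\qquad\sum_jh_jd_j=2\int_R\kappa^2u .
\end{equation}
\end{prop}

For $h=0$, this is the equation of \cite{KKR} for the conjugate variation field, written in a frame of its homogeneous solutions. The first relation in (\ref{heights}) also comes from \cite{KKR}.
\vskip .1in

{\bf Proof}: Let $\theta=N\,du-u\,dN-h\,dF$. Its divergence is $(\calL u-2h)N=0$. So $\theta\circ J$ is closed, and $\epsilon$ exists. Explicitly,
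\begin{equation}\label{eps2}
d\epsilon(X)=du(JX)\,N+dF\big((uS-h)JX\big).
\end{equation}
The vector $\Delta\epsilon$ is a multiple of $d\theta=2\,dN\wedge du$, so it is tangent to $F$. Also $\langle d\epsilon,dN\rangle=-\tr\big(S(uS-h)J\big)=0$, since $S(uS-h)$ is symmetric. Hence $\calL\tilde u=\langle\epsilon,\calL N\rangle=0$.

On $\gamma_j$ we have $du(\eta)=0$, and $\eta$ is an eigenvector of $S$. So (\ref{eps2}) gives $\epsilon'=(u\langle S\eta,\eta\rangle-h)e_j$. The first relation in (\ref{heights}) says that $\epsilon$ is single valued. For the second, Stokes' theorem gives
$$\sum_jh_jd_j=\int_{\del R}\langle F,d\epsilon\rangle=\int_R\langle dF\wedge d\epsilon\rangle=-\int_R\tr(uS-h)=2\int_R(h-u).$$
Finally, integrating $\calL u=2h$ over $R$ shows that $\int_R(h-u)=\int_R\kappa^2u$. \hfill$\square$

\begin{prop}\label{criterion}
Assume (A1), and suppose both cousins are in general position. If $u$ is $G$-invariant, $\calL u=2h$ is constant, and $\int_R\kappa^2u=0$, then $u=0$.
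\end{prop}

{\bf Proof}: Construct $\epsilon$ on $F=F^-$. By (\ref{heights}) and general position, every $h_j$ is zero. Choose $\epsilon(P_0)=0$. Then $\epsilon$ vanishes at each corner, and so it is parallel to $e_j$ along $\gamma_j$. Thus $\tilde u$ vanishes on $\del R$, and $\tilde u\equiv0$ by Lemma \ref{max}.

We may now write $\epsilon=dF^-(Y)$ for a vector field $Y$ on $R$. The tangential and normal parts of (\ref{eps2}) are
$$\nabla_XY=(uS^--h)JX,\qquad\langle S^-X,Y\rangle=du(JX).$$
Put $Z=JY$. Since $JS^-J=-S^+$, these equations become
$$\nabla_XZ=(h-uS^+)X,\qquad\nabla u=S^+Z .$$
They say that $d\big(dF^+(Z)-uN^+\big)=h\,dF^+$. Hence, for some constant vector $a$,
$$dF^+(Z)-uN^+=hF^++a .$$
Along $\gamma_j$ the field $Z$ is tangent to the side. Taking the inner product with $e_j^+$ gives $hd_j^++\langle a,e_j^+\rangle=0$ for all $j$. General position of $F^+$ forces $h=0$ and $a=0$. Therefore $u=0$. \hfill$\square$

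\section{Admissible surfaces}\label{adm-sec}

\subsection{The mirror planes of the cousins}

We keep the normalization $\lambda=1$ and study $F=F^+$. The results for $F^-$ are dual. The curves $F(\gamma_2)$ and $F(\gamma_3)$ are planar, with curvatures $1-\kappa$ and $1+\kappa$. Their total turning angles are
$$t_2=\ell_2-k_2,\qquad t_3=\ell_3+k_3 .$$
The frame $e_2,e_3,N$ at $P_2$ is orthonormal, and in this frame
\begin{equation}\label{frame}
e_1=-\cos t_2\,e_3-\sin t_2\,N,\qquad e_4=-\cos t_3\,e_2-\sin t_3\,N .
\end{equation}
The angle of $R$ at $P_0$ gives $\langle e_1,e_4\rangle=-c_q$. Together with the dual relation, this yields
\begin{equation}\label{trig}
\sin(\ell_3+k_3)\sin(k_2-\ell_2)=c_q=\sin(\ell_2+k_2)\sin(k_3-\ell_3).
\end{equation}

\begin{prop}\label{general}
If (A1) and (A2) hold, then both cousins are in general position.
\end{prop}

{\bf Proof}: By (A2) and (\ref{trig}), we have $0<t_3<\pi$ and $-\pi<t_2<0$. Place the origin at $F(P_2)$, so that $d_2=d_3=0$. By (\ref{frame}), general position means that $d_1\sin t_3-d_4\sin t_2\neq0$. It is therefore enough to show that $d_1$ and $d_4$ are negative. We have
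$$-d_1=\int_{\gamma_2}\cos\beta_2\,ds,\qquad-d_4=\int_{\gamma_3}\cos\beta_3\,ds,$$
where $\beta_2$ and $\beta_3$ are the turning angles measured from $P_1$ and $P_3$, respectively. By (A1), $\kappa$ increases along both curves toward $P_2$.

Suppose $\beta$ is convex and increasing on $[0,L]$, with $\beta(0)=0$ and $\beta(L)<\pi$. Then $\beta(s)\leq s\beta(L)/L$, so
$$\int_0^L\cos\beta\,ds\geq L\sin\beta(L)/\beta(L)>0 .$$
This applies to $\beta_3$, and shows that $d_4<0$.

The function $\beta_2$ is concave. It may be positive on an initial arc, after which it decreases to $t_2$. The preceding estimate applies to $-\beta_2$ on the final arc. It remains to show that $\beta_2<\pi/2$.

On $\gamma_2$ we have $\omega_{xx}\geq0$, because $\omega_x\leq0$ in $R$ with equality on this side. Put $\mu=e^\omega+Qe^{-\omega}$. By (\ref{gauss}),
$$\del_y(\omega_y^2+\mu^2)=-2\omega_y\omega_{xx}\geq0 .$$
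Since $\omega_y(P_1)=0$, it follows that $\omega_y^2\geq\mu_0^2-\mu^2$, where $\mu_0=\mu(P_1)$. Also $\omega_y<0$ on the open side, by the strong maximum principle. On the initial arc where $\kappa<1$, the function $\mu$ decreases, and
$$\del_y\beta_2=e^\omega-Qe^{-\omega}=\frac{\mu_y}{\omega_y}\leq\frac{-\mu_y}{\sqrt{\mu_0^2-\mu^2}} .$$
Hence $\beta_2\leq\arccos(\mu/\mu_0)<\pi/2$ on this arc. Beyond it, $\beta_2$ decreases. \hfill$\square$

\subsection{Embeddedness}

Now let $\lambda$ be arbitrary. Define the {\em brackets} $[ij]$ on $R$ by $dz_i\wedge dz_j=[ij]\,dA$. Up to sign, $[ij]$ is the normal component of the Killing field $\nabla z_i\times\nabla z_j$, which translates along $S_i\cap S_j$. So it is a Jacobi field, and it is even across $\gamma_i$ and $\gamma_j$. Along $\gamma_j$ we have $z_j'=0$ and $\del_\eta z_i=\langle n_i,n_j\rangle$. This gives the following boundary values.
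$$\begin{array}{c|cccc}
 & \gamma_1 & \gamma_2 & \gamma_3 & \gamma_4\\ \hline
{[12]} & -z_2' & z_1' & c_pz_2' & c_qz_2'-c_rz_1'\\
{[23]} & -c_pz_2' & -z_3' & z_2' & c_rz_3'\\
{[34]} & c_pz_4'-c_qz_3' & -c_rz_3' & -z_4' & z_3'\\
{[41]} & z_4' & c_rz_1' & -c_pz_4' & -z_1'\\
{[13]} & -z_3' & 0 & z_1' & c_qz_3'\\
{[24]} & -c_qz_2' & -z_4' & 0 & z_2'
\end{array}$$

\begin{prop}\label{embed}
Let $f$ be admissible. Then each of these six brackets $[ij]$ is positive in the interior of $R$ and on the open sides $\gamma_i$ and $\gamma_j$. Each $z_i$ is strictly monotone along every side other than $\gamma_i$, and has no interior critical point. Moreover, $f(R)\subset T$ and $f$ is an embedding.
\end{prop}

{\bf Proof}: By (A3), the bracket $[13]$ is nonnegative on $\gamma_2\cup\gamma_4$. It is Neumann on the other two sides, so $[13]\geq0$ by Lemma \ref{max}. Dually, $[24]\geq0$. Together with (A3), this shows that every entry of the table is nonnegative. By Lemma \ref{max}, all six brackets are nonnegative on $R$.

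Each bracket $[j,j+1]$ is nonzero at $P_j$. By the strong maximum principle it is positive in the interior and on the open sides $\gamma_j$ and $\gamma_{j+1}$. The table then shows that $[13]$ and $[24]$ are not identically zero, so the same argument applies to them. This proves the first two statements.

By monotonicity, $z_i>0$ on $\del R\setminus\gamma_i$. Since $z_i$ has no interior critical point, $z_i>0$ on $R\setminus\gamma_i$. Thus $f(R)$ lies in $T$ and meets $S_i$ only along $\gamma_i$.

The function $z_2$ increases along $\gamma_3\cup\gamma_4$, decreases along $\gamma_1$, and vanishes on $\gamma_2$. Having no interior critical point, each of its level sets is a single arc or the point $P_0$. Since $[23]>0$, the function $z_3$ is strictly monotone on each such arc. So $f$ is injective on $R$, and hence on $\Sigma$. \hfill$\square$

\subsection{Persistence}

\begin{prop}\label{persist}
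The admissible surfaces form an open and closed subset of the reflection surfaces, in the smooth topology.
\end{prop}

{\bf Proof}: The coordinates of Lemma \ref{coords} vary continuously with $f$, and so does $\zeta$. Conditions (A1) and (A3) are clearly closed.

Condition (A2) is open. For $\lambda>0$, equality in (A2) is excluded by (\ref{trig}). For $\lambda=0$, the metric $\kappa^2e^{2\omega}(dx^2+dy^2)$ has curvature $1$, geodesic sides, and angles $\pi-\pi/q$, $\pi/2$, $\pi/2$, $\pi/2$. It is therefore a convex spherical quadrilateral, and its side lengths $k_j$ are less than $\pi$. Thus (A2) is also closed.

Suppose (A1) holds. Then $-\omega_x>0$ off $\gamma_2\cup\gamma_4$. By the Hopf boundary point lemma, its normal derivative on these two sides is nonzero away from $P_0$. This includes the three right-angled corners, after reflection across $\gamma_1$ or $\gamma_3$. These facts persist under perturbation. Near $P_0$, the sign of $\omega_x$ is fixed by (\ref{corner}), uniformly for nearby surfaces. With the dual argument, this shows that (A1) is open.

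Now let $f$ be admissible. Each of the eight inequalities in (A3) says that a bracket $[j,j+1]$ is nonnegative along one of the two sides through $P_j$. The bracket is positive on this side, except perhaps at the far endpoint. Its value at that endpoint depends only on $T$.

Suppose the value is zero and the far endpoint is a right-angled corner. Reflect across the side in question. The corner becomes a smooth boundary point, and the Hopf lemma shows that the bracket has nonzero derivative there along the side. So six of the eight inequalities persist. The two which remain have far endpoint $P_0$. They are $z_2'\leq0$ on $\gamma_1$ and $z_3'\geq0$ on $\gamma_4$.

These two follow from the others. Let $z=z_2$ or $z_3$. The Hessian of $z$ is diagonal in curvature coordinates, so $z_{xy}=\omega_yz_x+\omega_xz_y$. For $X=-e^{-\omega}z_x$ and $Y=-e^{-\omega}z_y$, this reads
$$X(x,y)=X(x,\tau)+\int_y^\tau(-\omega_x)Y,\qquad Y(x,y)=Y(1,y)+\int_x^1(-\omega_y)X .$$
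The data $X(x,\tau)$ and $Y(1,y)$ are nonnegative, by the inequalities on $\gamma_3$ and $\gamma_2$. The kernels are nonnegative by (A1). Iterating this Volterra system gives $X,Y\geq0$ on $R\setminus\{P_0\}$, which contains both of the remaining inequalities. \hfill$\square$

\subsection{The minimal surfaces}

\begin{prop}\label{start}
Suppose $H=0$, the piece $f(R)$ is embedded in $T$, and $I\geq0$ on $H_0^1(R)$. Then $f$ is admissible.
\end{prop}

{\bf Proof}: The arc $\gamma_j$ cuts off a region $D_j$ from a face of $T$. This region contains the vertex lying on $S_{j-1}\cap S_{j+1}$. Let $\phi\leq\pi/2$ be the angle of the face at that vertex. Its other two angles are $\pi/2$ and some $\psi\leq\pi/2$.

By Gauss--Bonnet, the total curvature of $\gamma_j$ toward $D_j$ is $\phi-K_0\operatorname{Area}(D_j)$. If $K_0\neq0$, this lies strictly between $\phi$ and $\pi/2-\psi$. If $K_0=0$, it equals $\phi<\pi/2$. The curvature of $\gamma_j$ is $\pm\kappa$, which does not change sign. So $\gamma_j$ curves toward $D_j$, and $k_j<\pi/2$.

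Let $z$ be one of the $z_i$, and let $\xi$ be its derivative along the unit normal of $\gamma_j$ pointing into $D_j$. With either orientation of the arc,
\begin{equation}\label{ode}
z''=-K_0z+\kappa\xi,\qquad\xi'=-\kappa z' .
\end{equation}

We next prove (A2) and (A3). We also find a Jacobi field $v$ which is nonnegative on $\del R$, Neumann on $\gamma_1\cup\gamma_3$, and not identically zero on $\gamma_4$.

{\em The case $K_0\leq0$.} Condition (A2) holds because $k_j<\pi/2$. With $k(s)=\int_0^s\kappa$, equation (\ref{ode}) gives
$$z'(s)=z'(0)\cos k(s)+\xi(0)\sin k(s)-K_0\int_0^sz(t)\cos\big(k(s)-k(t)\big)\,dt .$$
So $z$ increases along the arc whenever $z'(0)\geq0$ and $\xi(0)\geq0$. This applies to $z_{j\pm1}$, starting from the endpoint where it vanishes, and proves (A3). It also applies to $z_3$ on $\gamma_1$, starting from $P_1$, and to $z_1$ on $\gamma_3$, starting from $P_2$. There $z'(0)=0$, and the normal points along an edge of $T$ away from the face $z=0$. By the table, we may take $v=[13]$.

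{\em The case $K_0=1$.} Let $z=z_{j\pm1}$, and start from the endpoint where $z$ vanishes. The union of $D_j$ with its mirror image in the edge $z=0$ is convex. So the mirror image of each point of $\gamma_j$ lies on the inner side of the tangent great circle at that point. This means $\xi\leq0$. Hence $z''\leq-z$. At the other endpoint, $z'$ has the sign of $\cos\phi\geq0$. Therefore $z'\geq0$ on the whole arc, and $\ell_j\leq\pi/2$ by Sturm comparison. This proves (A2) and (A3).

On the cousin $F^+$, take $v=-\langle N,e_2\rangle$. It vanishes on $\gamma_2$. It is Neumann on $\gamma_1\cup\gamma_3$, because $e_2$ is orthogonal to $e_1$ and $e_3$. On these two sides it is the sine of the turning angle measured from $\gamma_2$, and this angle lies in $[0,\pi)$. On $\gamma_4$ it equals $\sin t_3\cos\beta$, where $\beta$ is the turning angle from $P_3$. Since $|\beta|\leq\max(\ell_4,k_4)\leq\pi/2$, the field $v$ has the required properties.

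In either case $v_-\in H^1_0(R)$ and $I(v_-)=0$. By stability $v_-$ is a Jacobi field. It vanishes on an open set, so it is zero, and $v\geq0$.

By (\ref{corner}), the positive part of $\omega_x$ vanishes near $P_0$. It also vanishes on $\gamma_2\cup\gamma_4$, and $I$ vanishes on it. By Lemma \ref{compare} it is a multiple of $v$, and hence zero. So $\omega_x\leq0$, and dually $\omega_y\leq0$. \hfill$\square$

\section{The proof of the main theorem}\label{proof-sec}

\subsection{The modulus is a local coordinate}

\begin{prop}\label{local}
Near an admissible surface, the reflection surfaces form a real analytic curve on which $\tau$ is a coordinate.
\end{prop}

{\bf Proof}: Write nearby surfaces as normal graphs of $G$-invariant functions $u\in C^{2,\sigma}$. Consider the analytic map
$$(u,H)\mapsto\big(H(u)-H,\ \tau(u)\big)\in C^{0,\sigma}\times\R,$$
where $H(u)$ is the mean curvature of the graph. By (\ref{tau-dot}), its derivative is
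$$(u,h)\mapsto\Big(\tfrac12\calL u-h,\ \frac2Q\int_R\kappa^2u\Big),$$
which is Fredholm of index zero. If $\lambda>0$, it is injective by Propositions \ref{criterion} and \ref{general}. If $\lambda\leq0$, it is injective by Proposition \ref{nonpos} in the appendix. Now apply the inverse function theorem. \hfill$\square$

\subsection{Compactness}

Below, $C$ and $\delta_0$ denote positive constants which depend only on the honeycomb.

\begin{lemma}\label{bounds}
Every admissible surface satisfies
$$\calA\leq\ell_1\ell_4,\qquad\ell_j\leq C,\qquad\ell_2+\ell_3\geq\delta_0,\qquad|H|\leq C,\qquad Q\tau\leq C .$$
Moreover, $\ell_2\leq\tau e^{C\tau}\ell_3$ and $\ell_3\leq\tau^{-1}e^{C/\tau}\ell_2$.
\end{lemma}

{\bf Proof}: By (A1), $e^{2\omega(x,y)}\leq e^{\omega(x,0)}e^{\omega(0,y)}$, which gives the first inequality. The functions $z_i$ are monotone along each side, and together they give a bi-Lipschitz embedding of $T$ in $\R^4$. Hence
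\begin{equation}\label{chord}
\ell_j\leq C\dist\big(f(P_{j-1}),f(P_j)\big)\leq C .
\end{equation}
The path $\gamma_2\cup\gamma_3$ joins two opposite edges of $T$, so $\ell_2+\ell_3\geq\delta_0$. If $\lambda>0$, then (A2) gives $\sqrt\lambda\,\delta_0<2\pi$, and this bounds $H$. By (\ref{flux}),
$$Q\tau=\int_R\kappa\,dA\leq\big(\calA(\alpha+\lambda\calA)\big)^{1/2}\leq C .$$
Equation (\ref{flux}) also gives $dm/dy\geq-C$. Jensen's inequality gives $m(\tau)\leq\log\ell_3$, and (A1) gives $m(0)\geq\omega(P_1)\geq\log(\ell_2/\tau)$. So $\ell_2\leq\tau e^{C\tau}\ell_3$. The last inequality is dual. \hfill$\square$
\vskip .1in

We use the curvature estimate of Rosenberg, Souam and Toubiana \cite{RST}. If a two-sided CMC surface in $M$ has a positive Jacobi field, then its second fundamental form at intrinsic distance $d$ from the boundary has norm at most $C/\min(1,d)$.

By Proposition \ref{embed}, the bracket $[j,j+1]$ extends evenly to a positive Jacobi field on the interior of the union of the copies of $R$ around $P_j$. The boundary of this union consists of copies of the two sides not containing $P_j$. Let $\delta_j$ be the intrinsic distance to $\gamma_j$. Choosing the best corner for each point of $R$, we obtain
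\begin{equation}\label{curv}
\kappa\leq\frac{C}{\min(1,\ \delta_1+\delta_3,\ \delta_2+\delta_4)} .
\end{equation}
By (A1), the shortest paths between opposite sides are $\gamma_2$ and $\gamma_3$. Thus $\delta_1+\delta_3\geq\ell_2$ and $\delta_2+\delta_4\geq\ell_3$.

Consider a sequence of admissible surfaces whose moduli lie in a compact subset of $(0,\infty)$. By Lemma \ref{bounds}, the lengths $\ell_2$ and $\ell_3$ are bounded below. So the quadrilaterals have bounded second fundamental form, bounded area and diameter, and widths bounded below in both directions. A subsequence therefore converges smoothly to a reflection surface, which is admissible by Proposition \ref{persist}.

Now start at the minimal surface, which is admissible by Proposition \ref{start}. By Propositions \ref{local} and \ref{persist}, it lies on an analytic curve of admissible surfaces parameterized by $\tau$. Suppose the maximal interval of this curve had an endpoint in $(0,\infty)$. We could then take an admissible limit there, and apply Proposition \ref{local} at the limit to extend the curve. So $f_\tau$ exists for all $\tau>0$. With Proposition \ref{embed}, this proves parts 1 and 2 of Theorem \ref{main-thm}.

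\subsection{The ends of the family}

By duality it suffices to let $\tau\to\infty$. We pass to subsequences freely, since the limit will turn out to be unique.

By (A1) and the Cauchy--Schwarz inequality, the segment at height $y$ has length at most $(\calA/y)^{1/2}$. It joins $S_2$ to $S_4$. In $T$, the distance to $E$ is comparable to $z_2+z_4$. So $\ell_3\to0$ and $f(\gamma_3)\to V_1$, and eventually $\ell_2\geq\delta_0/2$.

Fix $\varepsilon>0$, and consider the part of $R$ mapped at distance at least $\varepsilon$ from $E$. There $\kappa$ is bounded, by (\ref{curv}). Also $y\leq C/\varepsilon^2$ on this part, so $\int\kappa\,dA\leq CQ/\varepsilon^2\to0$ over it. Thus the surfaces subconverge smoothly away from $E$, and every limit piece is totally umbilic.

We claim that $f(\gamma_1)$ stays away from $E$. Since $H$ is bounded, the monotonicity formula for the complete surface bounds $\calA$ from below. So $\ell_1$ is bounded below. By (\ref{chord}), one endpoint of $f(\gamma_1)$ stays away from $S_1\cap E=\{V_3\}$. Near that endpoint the curvature is bounded, and $\gamma_1$ leaves $S_4$ or $S_2$ at a definite angle. Along $\gamma_1$, the function $z_4$ increases and $z_2$ decreases. It follows that $z_2+z_4$ is bounded below on $\gamma_1$, as claimed.

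The limit piece containing $\gamma_1$ meets $S_1$, $S_2$ and $S_4$ orthogonally, so it lies on a sphere about $V_3$. By the curvature bound, it continues over the sector of this sphere between these three mirrors, away from $E$. It acquires no boundary on $S_3$, because $f(\gamma_3)\to V_1$. The limit lies in $T$, so the tip of the sector is a point $O\in E$.

The circular arc in this sector at distance $\varepsilon$ from $O$ is the limit of the images of curves $\Gamma\subset R$ joining $\gamma_2$ to $\gamma_4$. The part of $R$ between $\gamma_1$ and $\Gamma$ converges smoothly to the truncated sector. Let $R'$ be the other part, which contains $\gamma_3$.

The function $z_2$ increases along $\gamma_4$ toward $P_0$, and $z_4$ increases along $\gamma_2$ toward $P_1$. Hence $z_2,z_4\leq C\varepsilon$ on $\del R'$ for large $\tau$. These functions have no interior critical points, so the same bounds hold on all of $R'$. Thus $f(R')$ is covered by $C/\varepsilon$ balls of radius $C\varepsilon$. By the monotonicity formula, it has area at most $C\varepsilon$.

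Suppose a point of $f(R')$ is at distance $d$ from $f(\Gamma)$. Reflect $R'$ by the finite group fixing $V_1$. The resulting surface is bounded only by copies of $\Gamma$. The monotonicity formula then shows that $R'$ has area at least $\min(1,d^2)/C$. So $f(R')$ lies within $C\sqrt\varepsilon$ of $O$. Since $\varepsilon$ is arbitrary and $f(\gamma_3)\to V_1$, we conclude that $O=V_1$. This proves part 3 and completes the proof of Theorem \ref{main-thm}. \hfill$\square$
\vskip .1in

{\bf Proof of Corollary \ref{main-cor}}: On the minimal surface, $\nu$ points into $D_1$, that is, toward the side containing $E$. This remains true along the family, because the surfaces are embedded. So $H\to H_+$ as $\tau\to\infty$, and dually $H\to-H_-$ as $\tau\to0$. The intermediate value theorem gives the first statement. Spheres in $\Hy^3$ have mean curvature greater than $1$, which gives the second. \hfill$\square$

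\section{Extensions and open questions}\label{questions}

In the hyperbolic cases we may divide by a torsion-free subgroup of finite index in $G$. The resulting closed hyperbolic manifold contains an analytic family of closed embedded CMC surfaces which realizes every $H\in[-1,1]$.

Along each family, (\ref{tau-dot}) and the first variation of area give
$$\frac{d}{d\tau}(\lambda\calA)=QH .$$
In $S^3$, the quantity $\lambda\calA$ is the Willmore energy of one quadrilateral. So the energy increases with $\tau$ wherever $H>0$. Does $f_\tau$ minimize the Willmore energy among $G$-invariant surfaces of its conformal type?

The problem list of \cite{HHT} also includes the Lawson surfaces $\xi_{k,l}$ with $k,l\geq2$, which we have not treated. Their quadrilaterals have two umbilic corners, so (A1) fails. Proposition \ref{conj} makes no use of the corner angles. Proposition \ref{criterion} needs (A1) only to exclude Dirichlet Jacobi fields. What is missing is a substitute for Proposition \ref{general}.

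Finally, one can ask what happens for honeycombs with ideal vertices, where the limiting spheres should become horospheres. One can also ask about fundamental polygons with more than four sides, where the two relations (\ref{heights}) no longer determine the heights.

\appendix

\section{The case $\lambda\leq0$}

This case occurs for the P surface itself, and in $\Hy^3$ when $|H|\leq1$. Here the argument of Lichnerowicz and Obata takes the place of conjugation.

\begin{prop}\label{nonpos}
Let $f$ be a reflection surface with $\lambda\leq0$. If $u$ is $G$-invariant, $\calL u=2h$ is constant, and $\int_R\kappa^2u=0$, then $u=0$.
\end{prop}

{\bf Proof}: Integrating the equation shows that $h=\lambda\bar u$, where $\bar u$ is the mean of $u$. Multiplying it by $u$ and integrating then gives
$$\int_R|\nabla u|^2=2\int_R\kappa^2u^2+2\lambda\int_R(u-\bar u)^2\leq2\int_R\kappa^2u^2 .$$
Let $\hat g$ be $\kappa^2$ times the induced metric. It suffices to prove that the first nonzero Neumann eigenvalue $\Lambda$ of $\hat g$ on $R$ is greater than $2$. The curvature of $\hat g$ is $\hat K=1-\lambda/\kappa^2\geq1$, and the sides of $R$ are geodesics.

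An eigenfunction $w$ extends to a smooth invariant solution of $\Delta w+\Lambda\kappa^2w=0$ on $\Sigma$. Near $P_0$, the function $\kappa^2$ is $|\zeta|^{2q-4}$ times a smooth positive function. Rotational symmetry then gives $w=w(P_0)+O(|\zeta|^q)$. Hence $|\hat\nabla w|^2=O(|\zeta|^2)$, with gradient $O(|\zeta|)$. So Bochner's formula integrates over $R$ with no boundary term. With all quantities taken in the metric $\hat g$, we get
$$0=\int|\hat\nabla^2w|^2+(\hat K-\Lambda)|\hat\nabla w|^2\geq\Big(\frac{\Lambda^2}2+(1-\Lambda)\Lambda\Big)\int w^2 .$$
Thus $\Lambda\geq2$.

If $\Lambda=2$, then $\hat\nabla^2w=-w\hat g$. So $\hat\nabla w$ is a holomorphic vector field on the rectangle, tangent to its sides. Its coefficient is $O(\varrho^{4/q-1})$ at $P_0$, so the singularity there is removable. By reflection it extends to a doubly periodic entire function, which is constant. A constant field tangent to all four sides is zero. Then $w$ is constant, a contradiction. \hfill$\square$

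\begin{thebibliography}{GKKRS}

\bibitem[ADNS]{ADNS} D. Anderson, H. Davis, J. Nitsche and L. Scriven. {\em Periodic surfaces of prescribed mean curvature}. Adv. Chem. Phys. 77:337--396, 1990.

\bibitem[BHS]{BHS} A. Bobenko, S. Heller and N. Schmitt. {\em Constant mean curvature surfaces based on fundamental quadrilaterals}. arXiv:2102.03153.

\bibitem[G]{G} K. Gro\ss e-Brauckmann. {\em New surfaces of constant mean curvature}. Math. Z. 214:527--565, 1993.

\bibitem[GKKRS]{GKKRS} K. Gro\ss e-Brauckmann, N. Korevaar, R. Kusner, J. Ratzkin and J. Sullivan. {\em Coplanar $k$-unduloids are nondegenerate}. arXiv:0712.1865.

\bibitem[HHT]{HHT} L. Heller, S. Heller and M. Traizet. {\em Complete families of embedded high genus CMC surfaces in the 3-sphere}, with an appendix by S. Charlton. arXiv:2108.10214.

\bibitem[HS]{HS} S. Heller and N. Schmitt. {\em Deformations of symmetric CMC surfaces in the 3-sphere}. arXiv:1305.4107.

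\bibitem[K]{K} H. Karcher. {\em The triply periodic minimal surfaces of Alan Schoen and their constant mean curvature companions}. Manuscripta Math. 64:291--357, 1989.

\bibitem[KPS]{KPS} H. Karcher, U. Pinkall and I. Sterling. {\em New minimal surfaces in $S^3$}. J. Differential Geom. 28:169--185, 1988.

\bibitem[KKR]{KKR} N. Korevaar, R. Kusner and J. Ratzkin. {\em On the nondegeneracy of constant mean curvature surfaces}. arXiv:math/0407153.

\bibitem[L]{L} H. B. Lawson. {\em Complete minimal surfaces in $S^3$}. Ann. Math. 92:335--374, 1970.

\bibitem[PS]{PS} U. Pinkall and I. Sterling. {\em On the classification of constant mean curvature tori}. Ann. Math. 130:407--451, 1989.

\bibitem[P]{P} K. Polthier. {\em New periodic minimal surfaces in $\Hy^3$}. Proc. Centre Math. Appl. Austral. Nat. Univ. 26:201--210, 1991.

\bibitem[RST]{RST} H. Rosenberg, R. Souam and E. Toubiana. {\em General curvature estimates for stable $H$-surfaces in 3-manifolds and applications}. J. Differential Geom. 84:623--648, 2010.

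\end{thebibliography}
\end{document}
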